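\documentclass{amsart}

\usepackage[english]{babel}
\usepackage{amssymb,amsfonts,amsmath,mathrsfs}
\usepackage{enumerate}
\usepackage[colorlinks]{hyperref}

\theoremstyle{definition}
\newtheorem{ntn}{Notation}
\newtheorem{dfn}[ntn]{Definition}
\theoremstyle{plain}
\newtheorem{lem}[ntn]{Lemma}
\newtheorem{prp}[ntn]{Proposition}
\newtheorem{thm}[ntn]{Theorem}
\newtheorem{cor}[ntn]{Corollary}
\theoremstyle{remark}
\newtheorem{que}[ntn]{Question}
\newtheorem{rmk}[ntn]{Remark}
\numberwithin{equation}{section}

\newcommand{\ideal}[1]{{\left\langle#1\right\rangle}}
\newcommand{\p}{\partial}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\I}{\mathscr{I}}
\newcommand{\J}{\mathscr{J}}
\newcommand{\M}{\mathscr{M}}
\newcommand{\T}{\mathscr{T}}
\renewcommand{\O}{\mathscr{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\reg}{\mathrm{reg}}

\DeclareMathOperator{\coker}{coker}
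\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}

\title[A characterization of discriminants]{Discriminants of stable maps and free divisors with only nodes and cusps in codimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the discriminants of stable map germs, in all dimensions, among reduced complex analytic germs.
As a consequence, a divisor as in the title whose normalization is smooth or a hypersurface must be the discriminant of a versal deformation.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The theory of free divisors grew out of the study of discriminants.
By theorems of Saito~\cite[(3.19)]{Sai80} and Looijenga~\cite[\S6]{Loo84}, the discriminant of a versal deformation of an isolated hypersurface or complete intersection singularity is a free divisor.
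In codimension one it has only nodes and cusps.
This means that, away from an analytic subset of codimension two in the divisor, it is locally defined by $x_1$, by $x_1x_2$ or by $x_1^2-x_2^3$.
In the hypersurface case its normalization is smooth.
Wirthm\"uller~\cite{Wir80} showed that the discriminant essentially determines the singularity.
We address the corresponding existence problem.

\begin{que}\label{q}
Which free divisors are discriminants of versal deformations?
More generally, which analytic germs are discriminants of stable maps?
\end{que}

Normal crossing divisors are the discriminants of versal deformations of collections of $A_1$-singularities.
Faber~\cite{Fab15} asked whether they are the only free divisors with just nodes in codimension one.
Liao--Schulze~\cite{LS14} confirmed this for quasihomogeneous divisors.
They present it as the first case of the problem of describing free divisors through their singularities in codimension one.
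Their proof rests on the following result.

\begin{thm}[{Granger--Schulze~\cite[Thm.~1.8]{GS14}}]\label{GS}
A free divisor germ with smooth normalization and only nodes in codimension one is normal crossing.
\end{thm}

Once cusps are admitted, every isolated hypersurface singularity contributes an example.
We prove that no other examples arise, and we allow the normalization to be an arbitrary hypersurface.

\begin{thm}\label{A}
Let $D$ be a divisor germ with normalization $\tilde D$.
\begin{enumerate}[(a)]
\item\label{Aa} $D$ is the discriminant of a versal deformation of finitely many isolated hypersurface singularities if and only if $D$ is free, has only nodes and cusps in codimension one, and $\tilde D$ is smooth.
\item\label{Ab} $D$ is the discriminant of a versal deformation of finitely many isolated hypersurface singularities and zero-dimensional complete intersections if and only if $D$ is free, has only nodes and cusps in codimension one, and each component of $\tilde D$ is smooth or a hypersurface singularity.
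\end{enumerate}
\end{thm}

Part~\eqref{Aa} contains Theorem~\ref{GS}, because every isolated hypersurface singularity other than $A_1$ deforms to $A_2$.

Theorem~\ref{A} comes from a criterion which is valid for arbitrary germs.
Let $X=(\CC^n,0)$, and let $\emptyset\ne D\subsetneq X$ be a reduced analytic germ whose ideal is generated by the entries of $f\in\O_X^r$.
Its Jacobian module is
\[
\J_D:=\ideal{\frac{\p f}{\p x_1},\dots,\frac{\p f}{\p x_n}}_{\O_D}\subset\O_D^r\subset\O_{\tilde D}^r.
\]
For a divisor this is the Jacobian ideal.

\begin{dfn}\label{det}
We call $\J_D$ a \emph{determinantal $\O_{\tilde D}$-module} if it is an $\O_{\tilde D}$-submodule of $\O_{\tilde D}^r$ and the following holds.
Each component $Y$ of $\tilde D$ embeds in a smooth germ $Z$ such that the corresponding summand $\M$ of $\J_D$ has a presentation
\begin{equation}\label{pres}
\O_Z^m\overset{A}{\longrightarrow}\O_Z^k\longrightarrow\M\longrightarrow0,\qquad m-k=\dim Z-n.
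\end{equation}
\end{dfn}

The difference $m-k$ can never be smaller.
The condition can be read off from two Betti numbers (see Lemma~\ref{size}).
Our main result answers Question~\ref{q}.
If the source of a map has smaller dimension than its target, we understand its discriminant to be its image (see \S\ref{s1}).

\begin{thm}\label{B}
A reduced germ $D$ is the discriminant of a stable multigerm if and only if $\J_D$ is a determinantal $\O_{\tilde D}$-module.
If $\tilde D$ is smooth, this holds if and only if $\J_D$ is an $\O_{\tilde D}$-module.
\end{thm}

For free divisors we obtain a converse to Looijenga's theorem.

\begin{thm}\label{C}
A divisor germ $D$ is the discriminant of a versal deformation of finitely many isolated complete intersection singularities if and only if $D$ is free and $\J_D$ is a determinantal $\O_{\tilde D}$-module.
\end{thm}

These results strongly restrict the normalization.
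They also yield an explicit classification in the quasihomogeneous case.

\begin{cor}\label{D}
Let $D$ be an irreducible free divisor germ with only nodes and cusps in codimension one.
\begin{enumerate}[(a)]
\item\label{Da} If $\tilde D$ is a hypersurface, then it is the product of a smooth germ and the hypersurface defined by the determinant of a generic square matrix.
\item\label{Db} Let $\tilde D$ be a complete intersection. If it is smooth in codimension three, or if $D$ has only finitely many limits of tangent hyperplanes at $0$, then $\tilde D$ is smooth.
\end{enumerate}
\end{cor}

\begin{cor}\label{E}
The quasihomogeneous free divisor germs with smooth normalization and only nodes and cusps in codimension one are exactly the discriminants of the simply laced Weyl groups, up to products with smooth germs.
\end{cor}

The cuspidal cross cap, defined by $z^2-x^2y^3$, has smooth normalization and only nodes and cusps in codimension one.
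It is not among the discriminants in $\CC^3$, so freeness cannot be omitted from Theorem~\ref{A}.
Neither can the hypothesis on the normalization.
The discriminant of binary cubics in $\CC^4$ is free and has only cusps in codimension one.
Its limits of tangent hyperplanes at $0$ form a twisted cubic, whereas those of the discriminant of a stable germ form a linear space.
Further free divisors arise as discriminants of singularities which are not complete intersections (see \cite{BEB09}).
We do not classify all free divisors with nodes and cusps, and we do not treat Faber's question without a hypothesis on the normalization.

The necessity of our conditions is classical (see \cite{Tei77}, \cite[\S\S4, 6]{Loo84}, \cite[Thms.~2.4, 2.5]{BEB09}).
The new point is the construction of the map from its discriminant.
Two special cases have close antecedents.
For the image of a finitely determined germ $(\CC^{n-1},0)\to(\CC^n,0)$ with $n\ge3$, the second statement of Theorem~\ref{B} follows from Mond's formula for the $\mathscr{A}_e$-codimension (see \cite{Mon91}).
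If $k=1$ in \eqref{pres}, our construction adapts that of a generating family of a Legendrian submanifold (see \cite{Zak76}, \cite[\S20]{AGV85}).
The relation between versality of Legendrian maps and freeness of their fronts is studied in \cite{Giv90,Her02,MNO24}.

The paper is organized as follows.

In \S\ref{s1}, we recall the properties of stable maps and deduce the necessity of our conditions (see Proposition~\ref{nec}).

In \S\ref{s2}, we give geometric criteria for $\J_D$ to be a determinantal $\O_{\tilde D}$-module (see Propositions~\ref{nc} and \ref{sm}).

In \S\ref{s3}, we extend the normalization map of a component of $D$ to a map $F\colon Z\to X$ such that $\coker dF$ surjects onto $\M$ (see Proposition~\ref{ext}).

In \S\ref{s4}, we turn this surjection into an isomorphism (see Proposition~\ref{iso}).
For $k=1$ this requires adding variables and a quadratic form.
For $k\ge2$ it is automatic, because otherwise $\CC^k\setminus\{0\}$ would parametrize a linear family of invertible matrices.

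In \S\ref{s5}, we study quasihomogeneous discriminants, and \S\ref{s6} completes the proofs.

\section{Stable maps and their discriminants}\label{s1}

For a smooth germ $Z$ we write $\Theta_Z:=\Der_\CC(\O_Z)$.
By $\Der_X(-\log D)\subset\Theta_X$ we denote the module of derivations preserving the ideal of $D$.
The map $\delta\mapsto\delta(f)$ gives an exact sequence
\begin{equation}\label{jac}
0\longrightarrow\Der_X(-\log D)\longrightarrow\Theta_X\longrightarrow\J_D\longrightarrow0.
\end{equation}
So the torsion free $\O_D$-module $\J_D$ is independent of $f$, and so is Definition~\ref{det}.
A divisor $D$ is free if $\Der_X(-\log D)$ is a free module.
By the Auslander--Buchsbaum formula, this means that $\J_D$ is Cohen--Macaulay.

Let $F\colon Z\to X$ be a map of smooth germs which is not a submersion, and set
\[
\T_F:=\coker(dF\colon\Theta_Z\to F^*\Theta_X).
\]
The critical space $C_F\subset Z$ is defined by the zeroth Fitting ideal of $\T_F$.
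In particular, $C_F=Z$ if $\dim Z<n$.
By the corank of $F$ we mean $\dim_\CC\coker dF(0)$.

A multigerm is a finite family of such maps $F_i\colon Z_i\to X$, where the $Z_i$ may have different dimensions.
It is \emph{stable} if the natural map
\begin{equation}\label{KS}
\Theta_X\longrightarrow\bigoplus_i\T_{F_i}
\end{equation}
is surjective.
This is Mather's infinitesimal stability (see \cite{Mat69}).
The \emph{discriminant} of the multigerm is $\bigcup_iF_i(C_{F_i})$.
If $\dim Z_i\ge n$ for all $i$, stability says that the fibers $F_i^{-1}(0)$ are isolated complete intersection singularities and that the $F_i$ form a versal deformation of their disjoint union (see \cite[\S6]{Loo84}).
Hypersurface singularities correspond to corank one.

We shall use the following standard facts (see \cite[\S\S4, 6]{Loo84} and \cite[Thm.~2.4]{BEB09}, and \cite{Mat69,MN20} for the transversality properties of stable maps and the case $\dim Z<n$).

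\begin{thm}\label{std}
Let $F\colon Z\to X$ be a stable germ of corank $k\ge1$ with discriminant $D$.
\begin{enumerate}[(a)]
\item\label{stda} The map $F\colon C_F\to D$ is the normalization, and $\T_F$ is a torsion free $\O_{C_F}$-module of rank $n-\dim D\ge1$.
\item\label{stdb} If $\dim Z\ge n$, then $D$ is a divisor with only nodes and cusps in codimension one, and $\T_F$ is Cohen--Macaulay.
\item\label{stdc} If $\dim Z\ge n$, then $C_F$ is the product of a smooth germ and the germ at $0$ of the variety of $k\times(k+\dim Z-n)$-matrices of rank less than $k$.
In particular, $C_F$ is smooth if and only if $k=1$.
\end{enumerate}
\end{thm}

\begin{prp}\label{nec}
Let $D$ be the discriminant of a stable multigerm $(F_i\colon Z_i\to X)$.
Then $\tilde D=\bigsqcup_iC_{F_i}$, and $\J_D\cong\bigoplus_i\T_{F_i}$ is a determinantal $\O_{\tilde D}$-module.
If $\dim Z_i\ge n$ for all $i$, then $D$ is a free divisor with only nodes and cusps in codimension one.
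\end{prp}

\begin{proof}
Set $D_i:=F_i(C_{F_i})$.
Let $f\in\O_X^r$ define any reduced germ which has $D_i$ as an irreducible component.
At a general point $z\in C_{F_i}$, Theorem~\ref{std}.\eqref{stda} shows that
\[
\im dF_i(z)=T_{F_i(z)}D_i=\ker df(F_i(z)).
\]
Since $\T_{F_i}$ is torsion free, $df$ therefore induces an injection
\begin{equation}\label{inj}
\T_{F_i}\hookrightarrow\O_{C_{F_i}}^r.
\end{equation}
Applying this to $D_i$ itself, we see that $\Theta_X\to\T_{F_i}$ has kernel $\Der_X(-\log D_i)$.
Surjectivity of \eqref{KS} then implies that
\begin{equation}\label{sum}
\Der_X(-\log D_i)+\Der_X(-\log D_j)=\Theta_X,\quad i\ne j.
\end{equation}

Suppose that $D_i\subset D_j$ for some $i\ne j$.
Pick $g$ in the ideal of $D_j$ whose order $\nu\ge1$ along $D_i$ is minimal.
Derivations in either summand of \eqref{sum} map $g$ to functions of order at least $\nu$ along $D_i$.
This is absurd, because some partial derivative of $g$ has order $\nu-1$.
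Hence the $D_i$ are the distinct irreducible components of $D$, and $\tilde D=\bigsqcup_iC_{F_i}$.

Now let $f$ define $D$.
By \eqref{KS} and \eqref{inj}, $\J_D$ is the image of $\bigoplus_i\T_{F_i}$ in $\O_{\tilde D}^r$.
The Jacobian matrices of the $F_i$ are presentations as in \eqref{pres}.

If $\dim Z_i\ge n$ for all $i$, then $\J_D$ is Cohen--Macaulay by Theorem~\ref{std}.\eqref{stdb}, so $D$ is free.
By uniqueness of versal deformations, $X$ is the product of a smooth germ and the bases of the miniversal deformations of the fibers $F_i^{-1}(0)$.
Each $D_i$ is pulled back from its own factor.
Thus distinct $D_i$ cross normally in codimension one, and Theorem~\ref{std}.\eqref{stdb} gives the last claim.
\end{proof}

\section{Jacobian modules over the normalization}\label{s2}

\begin{ntn}\label{branch}
Suppose that $\J_D$ is an $\O_{\tilde D}$-module.
Let $D'$ be an irreducible component of $D$, of codimension $q$ in $X$, and let $\pi\colon Y\to D'\subset X$ be its normalization.
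We denote by $\M\subset\O_Y^r$ the corresponding summand of $\J_D$.
It is a torsion free $\O_Y$-module of rank $q$.
Its essential feature is that
\begin{equation}\label{gen}
\M=\sum_{j=1}^n\O_X\varphi_j,\qquad\varphi_j:=\frac{\p f}{\p x_j}\circ\pi,
\end{equation}
with coefficients in $\O_X$ rather than $\O_Y$.
The surjection $\Theta_X\to\M$ has kernel $\Der_X(-\log D')$.
\end{ntn}

\begin{lem}\label{size}
Let $Y$ have codimension $c$ in a smooth germ $Z$, and let $A$ be a $k\times m$ presentation matrix of $\M$ over $\O_Z$.
Then $m-k\ge\dim Z-n$.
In case of equality the following hold.
\begin{enumerate}[(a)]
\item\label{sizea} Equality holds also for a minimal presentation.
\item\label{sizeb} If $c\ge1$, then $q=1$ and $c=m-k+1$.
\item\label{sizec} Equality holds also for a minimal presentation with respect to a minimal embedding of $Y$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $\dim Z-n=c-q$.
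If $c=0$, counting ranks gives $m-k\ge-q$.
If $c\ge1$, the $k\times k$-minors of $A$ have zero set $Y$.
The bound for the height of determinantal ideals then gives $m-k\ge c-1\ge c-q$.
This proves the inequality and \eqref{sizeb}.
Passing to a minimal presentation does not increase $m-k$, which proves \eqref{sizea}.

For \eqref{sizec} we may assume that $A$ is minimal and $c\ge1$.
If $k=1$, then $\M\cong\O_Y$ and $Y$ is a complete intersection, so equality holds for every embedding.
Let $k\ge2$.
The ideal of $k\times k$-minors is perfect by \eqref{sizeb}, and it is generically reduced since $q=1$.
So it is the ideal of $Y$.
As it lies in $\mm_Z^2$, the embedding is already minimal.
\end{proof}

The hypothesis on the singularities in codimension one enters only through the next statement.
For nodes it reduces to the equality of the Jacobian ideal and the conductor in \cite{GS14}.

\begin{prp}\label{nc}
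Let $D$ be a free divisor germ with only nodes and cusps in codimension one.
Then $\J_D$ is a maximal Cohen--Macaulay ideal of $\O_{\tilde D}$.
It is determinantal if each component of $\tilde D$ is smooth or a hypersurface singularity.
\end{prp}

\begin{proof}
For $f=x_1x_2$, the ideal $\J_D=\ideal{x_1,x_2}$ is the conductor and hence an ideal of $\O_{\tilde D}$.
For $f=x_1^2-x_2^3$, we have $\J_D=\ideal{x_1,x_2^2}$ and $\O_{\tilde D}=\O_D+\O_Dt$ where $t=x_1/x_2$.
Since $tx_1=x_2^2$ and $tx_2^2=x_1x_2$, again $\J_D$ is an ideal of $\O_{\tilde D}$.

In general, the support of $N:=\J_D\O_{\tilde D}/\J_D$ therefore has codimension at least two in $D$.
Suppose that $N\ne0$, and let $\pp\subset\O_D$ be a minimal prime of $N$.
By freeness $\depth(\J_D)_\pp\ge2$, so $\Ext^1(N_\pp,(\J_D)_\pp)=0$.
Then $N_\pp$ is a direct summand of the torsion free module $(\J_D\O_{\tilde D})_\pp$, a contradiction.

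If a component $Y$ of $\tilde D$ is a hypersurface in a smooth germ $Z$, then $\dim Z=n$.
The summand $\M$ has projective dimension one over $\O_Z$, so it is presented by a square matrix.
\end{proof}

For smooth normalization, no freeness is needed to control the presentation.

\begin{prp}\label{sm}
If $\tilde D$ is smooth and $\J_D$ is an $\O_{\tilde D}$-module, then $\J_D$ is determinantal.
\end{prp}

\begin{proof}
We use Notation~\ref{branch}.
Since $d\pi$ is injective, $\T_\pi$ has projective dimension at most one over $\O_Y$.
As $f\circ\pi=0$, the map $df$ induces a surjection $\T_\pi\to\M$.

By Seidenberg~\cite{Sei66}, derivations of $\O_{D'}$ extend to its normalization $\O_Y$.
Hence $\Theta_X\to\T_\pi$ vanishes on $\Der_X(-\log D')$.
It thus induces an $\O_X$-linear section $\M\to\T_\pi$ of the above surjection.
Since $\pi$ is finite, depth over $\O_X$ and over $\O_Y$ agree, and therefore
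\[
\depth\M\ge\depth\T_\pi\ge\dim Y-1.
\]
So there is a resolution $0\to\O_Y^m\to\O_Y^k\to\M\to0$, and $m-k=-q=\dim Y-n$.
\end{proof}

\section{Extension of the normalization map}\label{s3}

In this section and the next, $\J_D$ is a determinantal $\O_{\tilde D}$-module.
We keep Notation~\ref{branch} and fix an embedding $Y\subset Z$ as in Definition~\ref{det}, of codimension $c$ and with ideal $\I\subset\O_Z$.
By Lemma~\ref{size}.\eqref{sizea}, we may take the presentation \eqref{pres} to be minimal.
If $k=1$ and $c=0$, we replace $Z$ by $Y\times(\CC,0)$.
So $\dim Z\ge n$ whenever $k=1$.

For any map $F=(F_1,\dots,F_n)\colon Z\to X$ extending $\pi$ there is a surjection
\begin{equation}\label{rho}
\rho\colon F^*\Theta_X\to\M,\qquad\frac\p{\p x_j}\mapsto\varphi_j.
\end{equation}
Our aim is to choose $F$ such that $\rho$ induces an isomorphism $\T_F\cong\M$.
Since $\I\M=0$, there is an $\O_Z$-linear map
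\[
d\otimes1\colon\I\otimes_{\O_Z}\M\to\Omega_Z^1\otimes_{\O_Z}\M,\qquad g\otimes\mu\mapsto dg\otimes\mu.
\]
In the following lemma we regard modules as sheaves on small representatives.

\begin{lem}\label{con}
Let $\eta\in\Omega_Z^1\otimes\M$ be an element whose image in $\Omega_Y^1\otimes\M$ vanishes on the smooth locus $Y_\reg$.
Then $\eta$ lies in the image of $d\otimes1$.
\end{lem}

\begin{proof}
If $c=0$, then $\eta=0$.
Let $c\ge1$.
By Lemma~\ref{size}.\eqref{sizeb}, the ideal of $k\times k$-minors of $A$ has grade $m-k+1$.
So the Buchsbaum--Rim complex of $A$ resolves $\M$ (see \cite[Thm.~A2.10]{Eis95}).
In particular, $\ker A$ is generated by vectors whose entries are zero or $k\times k$-minors of $A$ up to sign, and these lie in $\I$.
Using $\I\M=0$ we obtain
\begin{equation}\label{tor}
\I\otimes_{\O_Z}\M\cong\Tor_1^{\O_Z}(\O_Y,\M)\cong\ker(A\colon\O_Y^m\to\O_Y^k).
\end{equation}
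Since $Y$ is normal, \eqref{tor} shows that sections of $\I\otimes\M$ over $Y_\reg$ extend to $Y$.

Over $Y_\reg$ the conormal sequence is locally split.
So it remains exact after tensoring with $\M$:
\[
0\longrightarrow\I\otimes\M\overset{d\otimes1}{\longrightarrow}\Omega_Z^1\otimes\M\longrightarrow\Omega_Y^1\otimes\M\longrightarrow0.
\]
Thus $\eta=(d\otimes1)(\gamma)$ on $Y_\reg$ for a unique section $\gamma$, which we extend to $Y$.
The equality persists on $Y$ because $\Omega_Z^1\otimes\M$ is torsion free over $\O_Y$.
\end{proof}

\begin{prp}\label{ext}
There is a map $F\colon Z\to X$ extending $\pi$ such that $\rho\circ dF=0$, that is,
\begin{equation}\label{crit}
\sum_{j=1}^ndF_j\otimes\varphi_j=0\quad\text{in }\Omega_Z^1\otimes\M.
\end{equation}
\end{prp}

\begin{proof}
Let $F'$ be any extension of $\pi$ and set $\eta:=\sum_jdF'_j\otimes\varphi_j$.
Over $Y_\reg$ we have $\Omega_Y^1\otimes\M\subset(\Omega_Y^1)^r$, and there the image of $\eta$ equals $d(f\circ\pi)=0$.
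By Lemma~\ref{con} and \eqref{gen}, $\eta=\sum_jdg_j\otimes\varphi_j$ for suitable $g_j\in\I$.
Then the $F_j:=F'_j-g_j$ define the desired map.
\end{proof}

\section{Non-degeneracy of the extension}\label{s4}

Let $F$ be as in Proposition~\ref{ext}.
We first write \eqref{crit} in terms of matrices.
The classes of $\varphi_1,\dots,\varphi_n$ span the $k$-dimensional vector space $\M/\mm_Z\M$.
After a linear change of coordinates on $X$, the first $k$ classes form a basis and the others vanish.
Then
\begin{equation}\label{B-matrix}
\varphi_{k+j}=\sum_{i=1}^kb_{i,j}\varphi_i,\quad j=1,\dots,n-k,
\end{equation}
for a $k\times(n-k)$-matrix $B=(b_{i,j})$ with entries in $\mm_Z$.
We take $A$ to be a minimal presentation matrix for the generators $\varphi_1,\dots,\varphi_k$.
Its entries lie in $\mm_Z$ as well.

Split $F$ into the columns $H:=(F_1,\dots,F_k)^t$ and $G:=(F_{k+1},\dots,F_n)^t$.
Tensoring \eqref{pres} with $\Omega_Z^1$ shows that \eqref{crit} is equivalent to
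\begin{equation}\label{key}
dH+B\,dG=A\,\beta
\end{equation}
for some column $\beta\in(\Omega_Z^1)^m$.

Let $V:=T_0Z$.
By \eqref{pres}, its dimension is $s:=(n-k)+m$.
For each row vector $\lambda\in\CC^k$, evaluation of forms at $0$ gives linear maps
\begin{align*}
\Phi\colon V&\to\CC^s,&v&\mapsto\bigl(dG(v),\,\beta(v)\bigr),\\
\Psi_\lambda\colon V&\to\CC^s,&v&\mapsto\bigl(\lambda\,dB(v),\,-\lambda\,dA(v)\bigr).
\end{align*}
The exterior derivative of \eqref{key} reads $dB\wedge dG=dA\wedge\beta+A\,d\beta$.
Multiplying by $\lambda$ and evaluating at $0$ yields the symmetry
\begin{equation}\label{sym}
\Psi_\lambda(v)\cdot\Phi(w)=\Psi_\lambda(w)\cdot\Phi(v),\quad v,w\in V,
\end{equation}
where the dot denotes the standard bilinear form on $\CC^s$.

\begin{lem}\label{frame}
If $\Phi$ is bijective, then $\rho$ induces an isomorphism $\T_F\cong\M$.
\end{lem}

\begin{proof}
By hypothesis, the entries of $dG$ and $\beta$ form a basis of $\Omega_Z^1$.
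Consider the automorphism $(a,b)\mapsto(a+Bb,b)$ of $F^*\Theta_X=\O_Z^k\oplus\O_Z^{n-k}$.
By \eqref{key} it transforms $dF$ into $(A\beta,dG)$, whose image is $A\O_Z^m\oplus\O_Z^{n-k}$.
So $(a,b)\mapsto a+Bb$ induces an isomorphism $\T_F\cong\coker A=\M$.
By \eqref{B-matrix} this is the map induced by $\rho$.
\end{proof}

The next lemma is the place where the coefficients in \eqref{gen} matter.

\begin{lem}\label{imm}
For each $\lambda\ne0$, the map $\Psi_\lambda$ is injective on $\ker dG(0)$.
\end{lem}

\begin{proof}
Suppose that $0\ne v\in V$ satisfies $dG(v)=0$ and $\Psi_\lambda(v)=0$.
By \eqref{key} also $dH(v)=0$.
Write $\CC[\epsilon]$ for the ring of dual numbers.
The ring homomorphism
\[
\theta\colon\O_Z\to\CC[\epsilon],\qquad g\mapsto g(0)+dg(v)\epsilon,
\]
is surjective because $v\ne0$.
It maps $F^*(\O_X)$ into $\CC$ because $dF(v)=0$.
It annihilates the entries of $\lambda A$ and $\lambda B$ because $\Psi_\lambda(v)=0$.

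Hence $a\mapsto\theta(\lambda a)$, for $a\in\O_Z^k$, induces an $\O_Z$-linear map $\psi\colon\M\to\CC[\epsilon]$.
It is surjective since $\lambda\ne0$.
We have $\psi(\varphi_i)=\lambda_i$ for $i\le k$, and $\psi(\varphi_i)=0$ for $i>k$ by \eqref{B-matrix}.
As $\O_X$ acts on $\M$ through $F^*$, equality \eqref{gen} gives $\psi(\M)\subset\CC$.
This is a contradiction.
\end{proof}

\begin{prp}\label{iso}
There are a smooth germ $Z'\supset Y$ and a map $F'\colon Z'\to X$ extending $\pi$ such that \eqref{rho} induces an isomorphism $\T_{F'}\cong\M$.
The map $F'$ has corank $k$.
If $k\ge2$, one can take $Z'=Z$ and $F'=F$.
If $k=1$, one can achieve $\dim Z'\ge n$.
\end{prp}

\begin{proof}
The statement on the corank follows from $\T_{F'}\cong\M$.

Suppose first that $k\ge2$.
Set $K:=\ker\Phi$ and $W:=(\im\Phi)^\perp\subset\CC^s$.
Since $\dim V=s$, these two spaces have the same dimension $e$.
By \eqref{sym}, $\Psi_\lambda$ maps $K$ into $W$.
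By Lemma~\ref{imm}, the map $\Psi_\lambda\colon K\to W$ is injective, and hence bijective, for all $\lambda\ne0$.
Its determinant is thus a homogeneous polynomial of degree $e$ in $\lambda$ without zeros on $\PP^{k-1}$.
This forces $e=0$, and Lemma~\ref{frame} applies to $F$.

Now let $k=1$.
Then $\M\cong\O_Y$, and $A$ is a row of generators of $\I$.
Let $y$ be the column of coordinates on $\CC^{n-1}$.
We embed $Y$ as $Y\times\{0\}$ in $Z':=Z\times(\CC^{n-1},0)$ and set
\[
A':=(A,\,y^t),\quad
G':=G+y,\quad
H':=H-By,\quad
\beta':=\begin{pmatrix}\beta\\-dB^t\end{pmatrix}.
\]
Then $A'$ presents $\M$ over $\O_{Z'}$, and \eqref{key} gives
\begin{equation}\label{key2}
dH'+B\,dG'=A'\beta'.
\end{equation}
The row $A'$ has length $m':=m+n-1$.
As $G'$ is a submersion, the space $K':=\ker dG'(0)$ also has dimension $m'$.
Consider the linear map
\[
\iota\colon K'\to\CC^{m'}\oplus\CC^{m'},\qquad v\mapsto\bigl(dA'(v)^t,\,\beta'(v)\bigr).
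\]
Any $v\in\ker\iota$ is annihilated by $dy$, $dA$ and $dB$, and then also by $dG$.
So $\iota$ is injective by Lemma~\ref{imm}.
Differentiating \eqref{key2} shows that $dA'\wedge\beta'$ vanishes on $K'$.
Thus $\iota(K')$ is a Lagrangian subspace for the standard symplectic form.

The Lagrangian Grassmannian is irreducible.
The complements of $\iota(K')$ form a non-empty Zariski open subset of it, and so do the graphs of symmetric matrices.
Hence there is a symmetric $m'\times m'$-matrix $Q$ over $\CC$ such that
\[
\beta'':=\beta'+Q\,(dA')^t
\]
is injective on $K'$.
Setting $H'':=H'+\frac12A'Q(A')^t$, equality \eqref{key2} becomes
\[
dH''+B\,dG'=A'\beta''.
\]
The map $F':=(H'',G')$ extends $\pi$, and $(dG',\beta'')$ is bijective on $T_0Z'$.
So Lemma~\ref{frame} applies to $F'$.
\end{proof}

\section{Quasihomogeneous discriminants}\label{s5}

A divisor germ is quasihomogeneous if, in suitable coordinates, it is defined by a weighted homogeneous polynomial with positive weights $w_1,\dots,w_n$.
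The Euler derivation $\chi=\sum_jw_jx_j\frac\p{\p x_j}$ is then logarithmic along each irreducible component.
The following observation is a variant of the description of simple singularities by the weights of their deformations.

\begin{lem}\label{ade}
If a versal deformation of an isolated hypersurface singularity has quasihomogeneous discriminant, then the singularity is of type $A$, $D$ or $E$.
\end{lem}

\begin{proof}
Write the deformation as $\Gamma(z,x)=0$, with coordinates $x$ as above.
Set $g:=\Gamma|_{x=0}$, and let $\J_g\subset\CC\{z\}$ be the ideal of partial derivatives of $g$.
By versality, the functions $g_j:=\frac{\p\Gamma}{\p x_j}\big|_{x=0}$ span the Tjurina algebra $R:=\CC\{z\}/(\ideal{g}+\J_g)$.

By the proof of Proposition~\ref{nec}, $\chi$ lies in the kernel of \eqref{KS}, so it lifts to the total space.
This means that $(\chi+\zeta)(\Gamma)=a\Gamma$ for a function $a(z,x)$ and a derivation $\zeta=\sum_l\zeta_l(z,x)\frac\p{\p z_l}$.
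Denote by $a_0$ and $\zeta_0$ their restrictions to $x=0$.
The terms of order zero and one in $x$ give
\[
\zeta_0(g)=a_0g,\qquad(a_0-\zeta_0)(g_j)=w_jg_j\quad\text{in }R.
\]
The derivation $\zeta_0$ preserves $\ideal{g}+\J_g$ and hence its radical, which is the maximal ideal.
So $a_0-\zeta_0$ acts on $R$, and all its eigenvalues are among the $w_j$.
Its eigenvalue on the residue field is $a_0(0)$, so $a_0(0)>0$ and $g\in\J_g$.

By Saito~\cite{Sai71}, there are coordinates $z$ such that $E(g)=g$ for a derivation $E=\sum_lq_lz_l\frac\p{\p z_l}$ with $0<q_l\le\frac12$.
The derivation $\zeta_0-a_0E$ annihilates $g$.
As the partial derivatives of $g$ form a regular sequence, its coefficients lie in $\J_g$.
Thus $a_0-\zeta_0=a_0(1-E)$ on $R$.
The socle of $R$ is spanned by the Hessian of $g$, which has degree $\sigma:=\sum_l(1-2q_l)$.
So $a_0(0)(1-\sigma)$ is an eigenvalue, and therefore $\sigma<1$.
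This inequality characterizes the types $A$, $D$ and $E$ (see \cite{Sai74}).
\end{proof}

\section{Proof of the main results}\label{s6}

\begin{proof}[Proof of Theorem~\ref{B}]
The condition is necessary by Proposition~\ref{nec}.
Conversely, let $\J_D=\bigoplus_i\M_i$ be a determinantal $\O_{\tilde D}$-module, decomposed according to the components $Y_i$ of $\tilde D$.
Proposition~\ref{iso} yields maps $F_i\colon Z_i\to X$ extending the maps $Y_i\to X$, together with isomorphisms $\T_{F_i}\cong\M_i$ induced by $df$.
These identify \eqref{KS} with the surjection in \eqref{jac}.
So the multigerm $(F_i)$ is stable.
Since $\M_i$ has support $Y_i$, its discriminant is $D$.
The second statement now follows from Proposition~\ref{sm}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
The conditions are necessary by Proposition~\ref{nec}.
For the converse, it suffices to check that $\dim Z_i\ge n$ in the preceding proof.
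For $k=1$ this is part of Proposition~\ref{iso}.
If $k\ge2$, then $Y_i$ is singular, because a maximal Cohen--Macaulay module of rank one on a smooth germ is cyclic.
So $\dim Z_i>\dim Y_i=n-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
In both parts the conditions are necessary by Proposition~\ref{nec} and Theorem~\ref{std}.\eqref{stdc}.
Conversely, they imply that $\J_D$ is determinantal by Proposition~\ref{nc}, with each $Y_i$ embedded as a hypersurface.
By Theorem~\ref{C} and its proof, $D$ is the discriminant of a versal deformation $(F_i\colon Z_i\to X)$ with critical spaces $Y_i$.

If $Y_i$ is smooth, then $F_i$ has corank one by Theorem~\ref{std}.\eqref{stdc}, so its fiber is a hypersurface singularity.
Otherwise its corank is at least two.
In that case Proposition~\ref{iso} retains the given embedding.
Then $\dim Z_i=n$, and the fiber is zero-dimensional.
\end{proof}

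\begin{proof}[Proof of Corollary~\ref{D}]
Part~\eqref{Da} follows from Theorem~\ref{A}.\eqref{Ab} and Theorem~\ref{std}.\eqref{stdc}.

For part~\eqref{Db}, note that $\J_D$ is a reflexive ideal of $\O_{\tilde D}$ by Proposition~\ref{nc}.
We claim that it is principal.
A complete intersection which is regular in codimension three is factorial (see \cite[XI, Cor.~3.14]{Gro68}), which settles the first case.
The blow-up of $\tilde D$ in $\J_D$ is the closure of the graph of the Gauss map.
In the second case it is finite and birational over the normal germ $\tilde D$, so it is an isomorphism.
This proves the claim.

If $\tilde D$ has codimension $c$ in a smooth germ $Z$, then $\J_D\cong\O_{\tilde D}$ is presented by a $1\times c$-matrix, and $c-1=\dim Z-n$.
So $\J_D$ is determinantal with $k=1$.
By the proof of Theorem~\ref{C}, $\tilde D$ is the critical space of a stable germ of corank one.
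It is smooth by Theorem~\ref{std}.\eqref{stdc}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{E}]
Let $D$ be a divisor with the stated properties.
By Theorem~\ref{A}.\eqref{Aa}, it is the discriminant of a versal deformation of finitely many isolated hypersurface singularities.
Its irreducible components are quasihomogeneous, so these singularities are of type $A$, $D$ or $E$ by Lemma~\ref{ade}.
The discriminant of the miniversal deformation of such a singularity is that of the Weyl group of the same type (see \cite{Bri71}).
The product decomposition in the proof of Proposition~\ref{nec} now shows that $D$ has the claimed form.

Conversely, Weyl group discriminants are quasihomogeneous.
In the simply laced case they have the remaining properties by \cite{Bri71} and Theorem~\ref{A}.\eqref{Aa}.
\end{proof}

\end{document}
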